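\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\atm}{\mathrm{atm}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title{Steady gravity currents with constant vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A gravity current is a steady two-dimensional flow in a horizontal channel which separates from one wall at a stagnation point and then runs past a region of fluid at rest. Von K\'arm\'an predicted the angle of separation in 1940, and Benjamin found the depth and speed of the current in 1968. We prove that such a flow exists. More generally, we allow the oncoming stream to have constant vorticity $\omega$, and show that a channel of height $H$ supports a gravity current if and only if $\omega<\sqrt{12g/H}$. The currents we construct have monotone free surfaces which meet the wall at $60^\circ$, and for large $\omega$ they contain critical layers. The proof treats the conformal map and the stream function as an elliptic system in a strip, following Haziot and Wheeler, and obtains the a priori bounds from a holomorphic form of the flow force.
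\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
When air is let into one end of a long horizontal channel full of water, it advances along the upper wall as a cavity while the water drains away beneath it. Turned upside down, and with a reduced value of gravity, the same picture describes a heavy fluid spreading along the ground. Flows of this kind are called \emph{gravity currents}. Their inviscid theory rests on two predictions. Von K\'arm\'an \cite{karman} argued that the interface meets the wall at $60^\circ$. Benjamin \cite{benjamin} showed that a steady current which conserves energy fills exactly half of the channel and travels at speed $\frac12\sqrt{gH}$. Both arguments assume that there is a solution of the Euler equations to which they apply. To our knowledge, the existence of this solution has not been proved.

One obstacle is that the solution has no small parameter. It is a front of fixed size, with a singular point where the free surface meets the wall. A second obstacle appears when the ambient flow is sheared, as it is in models of atmospheric density currents \cite{xu}. The oncoming stream may then reverse direction, so that the stream function cannot serve as a coordinate, and nothing evident prevents the surface from overhanging.

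In this paper we construct Benjamin's current, together with its counterpart for every constant vorticity which the conservation laws permit. We use the formulation which Haziot and Wheeler \cite{hw} introduced for solitary waves. The conformal map and the flow are described by two harmonic functions in a strip, coupled through the boundary conditions, and estimates are obtained by splitting this system into two scalar problems.

\subsection{Presentation of the problem}
The channel is $0<Y<H$. The moving fluid occupies a domain $\Omega$ bounded by the bed $Y=0$, the \emph{lid} $\{(X,H):X\le0\}$, and a free surface $\cS$. The latter is an embedded $C^1$ curve which starts at the \emph{front} $(0,H)$ and otherwise lies in the open channel. For large $X$ it is a graph converging to a height $h\in(0,H)$.

In the frame of the front, the velocity $(U,V)$ and the pressure $P$ belong to $C^1(\Omega)\cap C(\overline\Omega)$ and satisfy
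\begin{subequations}\label{euler}
\begin{equation}
U_X+V_Y=0,\qquad UU_X+VU_Y=-P_X,\qquad UV_X+VV_Y=-P_Y-g\qquad\text{in }\Omega,
\end{equation}
where $g>0$. The vorticity is a constant,
\begin{equation}
U_Y-V_X=\omega\qquad\text{in }\Omega .
\end{equation}
The boundary conditions are
\begin{equation}
(U,V)\text{ is tangent to }\partial\Omega,\qquad P=P_\atm\text{ on }\cS,\qquad U=V=0\text{ at }(0,H).
\end{equation}
Finally, the flow is laminar at both ends of the channel. Uniformly in $Y$,
\begin{equation}\label{asym}
(U,V)\to\begin{cases}(A+\omega(Y-H),0)&\text{as }X\to-\infty,\\ (q_*+\omega(Y-h),0)&\text{as }X\to+\infty,\end{cases}
\qquad\text{with }A>0,\ q_*>0.
\end{equation}
\end{subequations}
We call a solution of \eqref{euler} a \emph{gravity current}. The constants $g,H,\omega$ are given, while $h,A,q_*$ are unknown. The signs in \eqref{asym} say that fluid arrives along the lid and leaves along the free surface. Nothing is assumed about the sign of $U$ on the bed.

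\subsection{Statement of the main results}
Our main theorem is the following.

\begin{theorem}\label{thm:main}
Let $g,H>0$ and $\omega<\sqrt{12g/H}$. Then there exists a gravity current with the following properties.
\begin{enumerate}[label=\rm(\roman*)]
\item Away from the front, $\cS$ is smooth and its height is strictly decreasing. Moreover $V<0$ in $\Omega$.
\item At the front, $\cS$ makes an angle of $60^\circ$ with the dry part $\{(X,H):X>0\}$ of the upper wall.
\item If $\omega\le0$, then $\cS$ is the graph of a function of $X$.
\end{enumerate}
\end{theorem}

The range of vorticities cannot be enlarged, and the asymptotic states are explicit.

\begin{theorem}\label{thm:nec}
If a gravity current exists, then $\omega<\sqrt{12g/H}$. The number $\gamma=\omega q_*/g$ lies in $(\sqrt3-3,\sqrt{24})$, it is uniquely determined by $\omega\sqrt{H/g}$, and
\begin{equation}\label{explicit}
\frac hH=\frac{24-\gamma^2}{3(4+\gamma)^2},\qquad q_*^2=2g(H-h),\qquad \frac A{q_*}=\frac{\gamma^2+6\gamma+12}{6(4+\gamma)}.
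\end{equation}
\end{theorem}

For $\omega=0$ these are Benjamin's values $h=H/2$ and $A=\frac12\sqrt{gH}$. Theorem~\ref{thm:nec} is a calculation with conservation laws, and in other variables such relations go back to \cite{benjamin,xu,mf}. What is new is Theorem~\ref{thm:main}, which says that these laws are the only obstruction.

\begin{remark}
When $\omega H>A$, which happens once $\omega\sqrt{H/g}$ exceeds approximately $0.70$, the oncoming flow is reversed near the bed and has a critical layer. We do not decide whether the surface overhangs for some $\omega>0$, and we do not prove uniqueness.
\end{remark}

\subsection{Historical considerations}
Benjamin \cite{benjamin} gave an approximate formula for the shape of the irrotational cavity, and Xu \cite{xu} extended his theory to uniform shear. Flows emerging from beneath a flat plate have been computed by Asavanant and Vanden-Broeck \cite{av} and, with constant vorticity, by McCue and Forbes \cite{mf}.

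The closest rigorous work is that of Chen, Walsh and Wheeler. In \cite{cww:fronts} they constructed global curves of bores in a two-layer irrotational fluid. In \cite{cww:extreme} they showed that along the curve of bores of depression, either the interface develops a vertical tangent or the solutions converge to a gravity current. They also confirmed von K\'arm\'an's angle for gravity currents. Because of the first alternative, this is a conditional existence result. Theorem~\ref{thm:main} with $\omega=0$ gives existence outright, although it does not decide which alternative occurs along their curve. Fronts forced by a surface pressure have recently been constructed in \cite{cwz:fronts}.

The singularity at the front is a relative of the corner of the highest Stokes wave. That wave was obtained as a limit of regular waves by Toland \cite{toland}, and its angle was determined in \cite{aft,plotnikov}. Varvaruca and Weiss \cite{vw,vw:vort} later treated such corners with a monotonicity formula.

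For waves with constant vorticity, conformal mappings were used for global bifurcation in \cite{csv} in the periodic case and in \cite{hw} in the solitary case; see \cite{cwz:general} for general vorticity. These theorems leave several alternatives for the end of the solution curve. Overhanging waves are now known to exist \cite{dpmw,ch}, so that one should not expect bounds on the slope in general. Here we exclude every degeneration except stagnation at the front, without bounding the slope.

\subsection{Outline of the paper}
We approximate a gravity current by flows in which the free surface descends a distance $a$ and then reattaches to a second horizontal lid. The flux is held at the value given by Theorem~\ref{thm:nec}, and the length of the surface is unknown. Since both lids are horizontal, the flow force determines the speed at the separation point as an explicit function of $a$. This speed tends to zero exactly when $a$ approaches the thickness $H-h$ of the current.

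Section~\ref{sec:form} writes this auxiliary problem as an elliptic system. In Section~\ref{sec:ff} we prove Theorem~\ref{thm:nec} and represent three holomorphic functions as Cauchy integrals. One of them is the derivative of the flow force flux function of \cite{klw,hw}. Section~\ref{sec:nodal} shows that monotonicity persists under continuation, and Section~\ref{sec:fa} computes a degree at $a=0$.

The a priori bounds are in Section~\ref{sec:unif}. The main danger is that a piece of the surface of fixed size might correspond to a vanishing interval of the conformal variable. We show that this would require $\omega^2H\ge12g$, which is precisely the threshold in Theorem~\ref{thm:nec}. In Section~\ref{sec:exist} we continue in $a$, pass to the limit, and find the angle. Appendix~\ref{app} records the continuation principle we use.

\subsection{Notation}
We write $w=x+iy$ and
\[
\cR=\{0<y<1\},\qquad B=\{y=0\},\qquad\Gamma=\{y=1\},\qquad\Gamma_L=\Gamma\cap\{0<x<L\}.
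\]
The trace of a function on $\Gamma$ is regarded as a function of $x$. H\"older spaces are denoted by $C^{k+\alpha}$. Unless we say otherwise, $c$ and $C$ are positive constants depending only on the dimensionless vorticity.

\section{Formulation}\label{sec:form}
\subsection{Stream function formulation}
From now on lengths are measured in units of $H$ and velocities in units of $\sqrt{gH}$, so that $g=H=1$. With $\Psi_Y=U$ and $\Psi_X=-V$, a gravity current satisfies
\begin{equation}\label{stream}
\begin{gathered}
\Delta\Psi=\omega\ \text{ in }\Omega,\qquad \Psi=0\ \text{ on the bed},\qquad \Psi=m\ \text{ on the lid and on }\cS,\\
|\nabla\Psi|^2=2(1-Y)\ \text{ on }\cS,
\end{gathered}
\end{equation}
where $m=A-\omega/2$. Conversely, \eqref{stream} gives a solution of the Euler equations with
\begin{equation}\label{pressure}
P-P_\atm=1-Y-\tfrac12|\nabla\Psi|^2+\omega(\Psi-m).
\end{equation}
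The laminar flow with flux $m$ and depth $d$ has velocity
\begin{equation}\label{qhat}
\hat q(d)=\frac md+\frac{\omega d}2
\end{equation}
at its top. In particular $\hat q(1)=A$ and $\hat q(h)=q_*$.

Except in the proof of Theorem~\ref{thm:nec}, we fix $\omega<\sqrt{12}$ and let $h,A,q_*,m$ be the numbers determined by \eqref{explicit}. We put $a_*=1-h$.

\subsection{Conformal mapping}
Let $0<a<a_*$. In the auxiliary problem the surface leaves the lid tangentially with speed $q_0>0$, and joins a second lid at height $1-a$, again tangentially. We describe the fluid domain as the image of $\cR$ under a holomorphic map $z=\xi+i\eta$ which takes $B$ to the bed and $\Gamma_L$ to the free surface. Both $L$ and $q_0$ are unknown. Let
\[
D=1-\eta,\qquad\psi=\Psi\circ z,\qquad\zeta=\psi-m-\tfrac12\omega D^2 .
\]
Thus $D$ is the distance below the upper wall. As in \cite{hw}, the two functions $\eta$ and $\zeta$ are harmonic, and the problem becomes
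\begin{subequations}\label{sys}
\begin{alignat}{2}
\Delta\eta=\Delta\zeta&=0&\qquad&\text{in }\cR,\\
\eta=0,\quad\zeta&=-A&&\text{on }B,\\
\zeta&=-\tfrac12\omega D^2&&\text{on }\Gamma,\\
D=0\ \text{ for }x\le0,\quad D&=a\ \text{ for }x\ge L&&\text{on }\Gamma,\\
(\zeta_y+\omega DD_y)^2&=(q_0^2+2D)|\nabla\eta|^2&&\text{on }\Gamma_L.\label{dyn}
\end{alignat}
\end{subequations}
We set
\[
z'=\eta_y+i\eta_x=e^{\sigma-i\theta},\qquad p=\psi_y|_\Gamma,\qquad q=(q_0^2+2D)^{1/2}\ \text{ on }\Gamma_L .
\]
Here $\theta$ is the angle of descent and $q$ is the speed on the surface. By a \emph{solution} of \eqref{sys} we mean one for which $\sigma$ and $\zeta$ are bounded and continuous on $\overline\cR$, the function $\theta$ vanishes on $B$ and on $\Gamma\setminus\overline{\Gamma_L}$, and $q_0>0$ and $p>0$ on $[0,L]$. Then $z'\to1$ as $x\to-\infty$.

The system splits into a problem for $\psi$,
\begin{equation}\label{psiprob}
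\Delta\psi=\omega e^{2\sigma}\ \text{ in }\cR,\qquad\psi=m\ \text{ on }\Gamma,\qquad\psi=0\ \text{ on }B,
\end{equation}
and a problem for $\sigma$,
\begin{equation}\label{sigprob}
\Delta\sigma=0\ \text{ in }\cR,\qquad\sigma=\log p-\log q\ \text{ on }\Gamma_L,\qquad\sigma_y=0\ \text{ on }\partial\cR\setminus\overline{\Gamma_L}.
\end{equation}
By the maximum principle, the extreme values of $\sigma$ are attained on $\overline{\Gamma_L}$.

\begin{lemma}[Regularity]\label{lem:reg}
For any solution of \eqref{sys}, $\psi\in C^{1+\alpha}(\overline\cR)$ for all $\alpha<1$. The functions $\sigma$ and $\theta$ are H\"older continuous on $\overline\cR$ and smooth away from the end points of $\Gamma_L$. In a vertical slab, the corresponding estimates depend only on a lower bound for $L$ and on bounds for $|\sigma|$, $\|\psi\|_{C^{1+\alpha}}$ and $1/p|_{\Gamma_L}$ in a slightly larger slab.
\end{lemma}
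\begin{proof}
Since $\sigma$ is bounded, $D$ is Lipschitz, and $L^r$ estimates for \eqref{psiprob} give $\psi\in C^{1+\alpha}$; see \cite[Chapter 9]{gt}. As $q=pe^{-\sigma}$ is bounded below, the Dirichlet data in \eqref{sigprob} are $C^\alpha$. Hence $\sigma$ and its conjugate are $C^\alpha$ up to $\Gamma_L$. Near an end point we take a square root of $w$ minus that point and reflect evenly across the Neumann side. This gives a Dirichlet problem in a half-disc, and hence $C^{\alpha/2}$ regularity in $w$.

If $z'\in C^{k+\alpha}$ near a point of $\Gamma_L$, then $D\in C^{k+1+\alpha}$, and Schauder estimates for \eqref{psiprob} give $p\in C^{k+1+\alpha}$. By \eqref{sigprob}, $z'\in C^{k+1+\alpha}$ there. On the rest of the boundary we reflect.
\end{proof}

\subsection{Velocity field in conformal variables}
We regard $U$ and $v:=-V$ as functions on $\cR$, so that $U+iv=(\psi_y+i\psi_x)/z'$. The function
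\begin{equation}\label{F}
F:=U+\omega D+iv=\frac{\zeta_y+i\zeta_x}{z'}
\end{equation}
is bounded and holomorphic, and $F\to A$ as $x\to-\infty$. Hence $v$ is harmonic and
\begin{equation}\label{CR}
U_x+\omega D_x=v_y .
\end{equation}
Moreover $v=0$ on $\partial\cR\setminus\Gamma_L$, while
\begin{equation}\label{surf}
U+iv=qe^{i\theta},\qquad D_x=\frac pq\sin\theta,\qquad (q^3)_x=3p\sin\theta\qquad\text{on }\Gamma_L .
\end{equation}

\section{Flow force}\label{sec:ff}
\subsection{Conjugate flows}
Define
\[
\beta(\tau)=\hat q(1-\tau)^2-2\tau,\qquad 0\le\tau<1 .
\]

\begin{proof}[Proof of Theorem~\ref{thm:nec}]
The field $(P-P_\atm+U^2,UV)$ is divergence free and has no flux through $\partial\Omega$. Thus the flow force $\int(P-P_\atm+U^2)\,dY$ has the same limit as $X\to\pm\infty$. By \eqref{pressure}, its value for the laminar flow $\hat\Psi$ of depth $d$ is
\[
\hat S(d)=\int_0^d\Big(1-Y+\tfrac12\hat\Psi_Y^2+\omega(\hat\Psi-m)\Big)\,dY,\qquad\text{and}\qquad \hat S'(d)=-\tfrac12\beta(1-d).
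\]
Together with the last condition in \eqref{stream}, this gives
\begin{equation}\label{conj}
\beta(1-h)=0,\qquad\int_0^{1-h}\beta(\tau)\,d\tau=0 .
\end{equation}
The first equation is $q_*^2=2(1-h)$. Subtracting $(1-h)$ times the first equation from the second and dividing by $(1-h)^2$, we find
\begin{equation}\label{msq}
\frac{m^2}{h^2}=1+\frac{\omega^2(1+2h)}{12}.
\end{equation}
Substituting $m/h=q_*-\omega h/2$ and $\omega^2(1-h)=\gamma^2/2$ turns \eqref{msq} into $3(4+\gamma)^2h=24-\gamma^2$. In particular $\gamma\ne-4$. Also $A/q_*=h+\gamma(1+h)/4$, and \eqref{explicit} follows.

Now $A>0$ is equivalent to $\gamma>-4$, and then $0<h<1$ is equivalent to $\sqrt3-3<\gamma<\sqrt{24}$. On this interval
\[
\omega=\frac\gamma{q_*}=\gamma(4+\gamma)\Big(\frac3{8(\gamma^2+6\gamma+6)}\Big)^{1/2}.
\]
The derivative has the sign of $(\gamma+3)(\gamma^2+6\gamma+6)+6>0$. So $\omega$ increases from $-\infty$ to $\sqrt{12}$.
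\end{proof}

These steps can be reversed, so that for every $\omega<\sqrt{12}$ the numbers \eqref{explicit} satisfy \eqref{conj}. We have $m>0$, since this holds at $\gamma=0$ and \eqref{msq} prevents $m$ from vanishing.

\begin{lemma}\label{lem:Q}
The function $Q(a)=\int_0^1\beta(ta)\,dt$ satisfies $Q(0)=A^2$ and $Q(a_*)=0$, and $Q'<0$ on $[0,a_*)$. Moreover
\[
\mu:=\frac1{A^2}+\frac\omega A>1 .
\]
\end{lemma}
\begin{proof}
Since $m\neq0$, both $\beta$ and $Q$ are strictly convex. We have $aQ'(a)=\beta(a)-Q(a)$, so that $Q(a_*)=Q'(a_*)=0$ by \eqref{conj}. Hence $Q'<0$ on $[0,a_*)$. Finally $Q'(0)=\frac12\beta'(0)=A^2-\omega A-1$.
\end{proof}

\subsection{Integral identities}
For $f$ on $[0,L]$ and $w\in\cR$, let
\[
\cK[f](w)=\int_0^L\frac{f(x')\,dD(x')}{1+e^{-\pi(w-x')}} .
\]
This function is holomorphic, is real on $B$, and tends to zero as $x\to-\infty$. Its imaginary part on $\Gamma$ is $fD_x$.

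\begin{proposition}\label{prop:cauchy}
Any solution of \eqref{sys} satisfies
\begin{equation}\label{cauchy}
z'=1-\cK[1],\qquad Fz'=A-\omega\cK[D],\qquad F^2z'=A^2+\cK[q^2-\omega^2D^2].
\end{equation}
The first two formulas do not use \eqref{dyn}.
\end{proposition}
\begin{proof}
The three left hand sides are bounded and holomorphic, are real on $\partial\cR\setminus\overline{\Gamma_L}$, and tend to $1,A,A^2$ as $x\to-\infty$. It therefore suffices to compare imaginary parts on $\Gamma_L$. There $\im z'=-D_x$ and $\im(Fz')=\zeta_x=-\omega DD_x$. Also $(U+iv)z'=p$, so that
\[
F^2z'=\frac{p^2}{z'}+2\omega Dp+\omega^2D^2z'=q^2\overline{z'}+2\omega Dp+\omega^2D^2z' .
\]
The imaginary part of this is $(q^2-\omega^2D^2)D_x$.
\end{proof}

Up to a change of the origin of $\eta$, the function $F^2z'$ is the one from which the flow force flux function in \cite{hw} is built. Eliminating $F$ and $z'$ from \eqref{cauchy} gives
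\begin{equation}\label{quad}
\big(A-\omega\cK[D]\big)^2=\big(1-\cK[1]\big)\big(A^2+\cK[q^2-\omega^2D^2]\big)\qquad\text{in }\cR,
\end{equation}
which is a form of the Babenko equation; compare \cite{csv}. As $x\to+\infty$ the kernel tends to $1$, and we obtain
\[
\frac{(A-\frac12\omega a^2)^2}{1-a}=A^2+\int_0^a(q_0^2+2\tau-\omega^2\tau^2)\,d\tau .
\]
The derivative of the left hand side with respect to $a$ is $\hat q(1-a)^2-\omega^2a^2$. This identity is therefore equivalent to
\begin{equation}\label{q0}
q_0^2=Q(a).
\end{equation}

We also need a formula for $p$. We have $\psi_y+i\psi_x=Fz'-\omega Dz'$. Inserting the first two formulas in \eqref{cauchy} and letting $y\to1$, we find
\begin{equation}\label{p}
p=\Pi(D)+\omega I,\qquad \Pi(\tau):=m+\tfrac12\omega(1-\tau)^2,\qquad I(x):=\int_0^L\frac{\operatorname{sgn}(x-x')\,(D(x)-D(x'))}{e^{\pi|x-x'|}-1}\,dD(x').
\end{equation}
If $D$ is nondecreasing on $\Gamma$, then
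\begin{equation}\label{I}
0\le I(x)\le\frac1\pi\int_0^L\frac{D(x)-D(x')}{x-x'}\,dD(x').
\end{equation}
The sign of the periodic analogue of $I$ was exploited in \cite{csv:down}.

\section{Nodal analysis}\label{sec:nodal}
We call a solution of \eqref{sys} \emph{monotone} if
\begin{equation}\label{nodal}
0<\theta<\pi\qquad\text{on }\Gamma_L .
\end{equation}
This allows the surface to overhang. As in \cite{csv,hw}, we study \eqref{nodal} through the vertical velocity. Differentiating $U^2+v^2=q_0^2+2D$ along $\Gamma_L$ and using \eqref{CR} and \eqref{surf}, we obtain
\begin{equation}\label{vbc}
Uv_y+vv_x=\kappa v\quad\text{on }\Gamma_L,\qquad\text{where }\kappa=\frac{(1+\omega U)p}{q^2}.
\end{equation}

\begin{proposition}[Closed condition]\label{prop:closed}
A solution of \eqref{sys} with $0\le\theta\le\pi$ on $\Gamma_L$ is monotone, and $v>0$ in $\cR$.
\end{proposition}
\begin{proof}
The harmonic function $v$ is nonnegative on $\partial\cR$. It does not vanish identically, since $a>0$. Hence $v>0$ in $\cR$. At a zero of $v$ on $\Gamma_L$ we would have $U=\pm q\neq0$, so that \eqref{vbc} would give $v_y=0$. This contradicts the Hopf lemma.
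\end{proof}

The open condition needs care at the end points of $\Gamma_L$, where $\theta$ vanishes and need not be differentiable. We state it so as to include the limit $a\to0$.

\begin{proposition}[Open condition]\label{prop:open}
Consider solutions of \eqref{sys} with $L_j\to L>0$ and $a_j\to a\ge0$. Suppose that $\sigma_j$, $p_j$ and $\theta_j/a_j$ converge locally uniformly on $\Gamma$, and that the limit of $p_j$ is positive on $[0,L]$. Suppose also that the limit $\vartheta$ of $\theta_j/a_j$ satisfies $\vartheta>0$ and $a\vartheta<\pi$ on $(0,L)$. Then the solutions are monotone for large $j$.
\end{proposition}
\begin{proof}
For $\varepsilon>0$ consider the harmonic function
\[
b=1+\im\frac1{w-i-i\varepsilon}+\im\frac1{w-L-i-i\varepsilon}\ge1 .
\]
At $w=i$ and $w=L+i$ we have $b=\varepsilon^{-1}+O(1)$ and $b_y=\varepsilon^{-2}+O(1)$. At these points the limit of $v_j$ vanishes and that of $U_j$ is positive. We can therefore fix $\varepsilon$, and then $\delta>0$, so that for large $j$
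\begin{equation}\label{barrier}
|\theta_j|<\tfrac\pi2,\qquad U_jb_y+v_jb_x>\kappa_jb\qquad\text{on }\Gamma_{L_j}\setminus\{\delta\le x\le L-\delta\}.
\end{equation}
On $[\delta,L-\delta]$ we have $0<\theta_j<\pi$ for large $j$.

Suppose that $\inf v_j/b=-t<0$. Since $v_j\to0$ as $|x|\to\infty$, the nonnegative harmonic function $v_j+tb$ has a zero. It must lie on the part of the boundary where $v_j<0$, and so in the set in \eqref{barrier}. There $(v_j+tb)_x=0$ and $(v_j+tb)_y<0$. By \eqref{vbc},
\[
-t\kappa_jb=U_jv_{jy}+v_jv_{jx}<-t(U_jb_y+v_jb_x),
\]
contradicting \eqref{barrier}. Hence $0\le\theta_j\le\pi$, and Proposition~\ref{prop:closed} applies.
\end{proof}

\section{Functional analytic formulation and linearized operators}\label{sec:fa}
\subsection{Functional analytic formulation}
Given $L>0$ and $s\in C([0,1])$, let $\tilde s$ be the bounded harmonic function in $\cR$ which equals $s(x/L)$ on $\Gamma_L$ and satisfies $\tilde s_y=0$ on the rest of the boundary. Let $\ell(s)$ be its limit as $x\to-\infty$. Let $\vartheta$ be the function vanishing on $B$ for which $\tilde s-i\vartheta$ is holomorphic. Then $\vartheta$ also vanishes on $\Gamma\setminus\overline{\Gamma_L}$.

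On $\Gamma$, the function $\vartheta$ is the singular convolution of $\tilde s$ with $1/(2\sinh(\pi x/2))$. This operator is bounded on $L^4$ and from $L^\infty$ to BMO \cite{stein}, and its kernel decays exponentially. Since $\vartheta=0$ on $(-L,0)$, it follows that
\begin{equation}\label{CZ}
\sup_{x_0}\|\vartheta\|_{L^4(x_0,x_0+1)}\le C\|s\|_\infty,\qquad\int_0^L|\vartheta|\,dx\le CL\|s\|_\infty,
\end{equation}
with $C$ independent of $L$.

For $a>0$ and $r\in\R$ we now put
\[
\sigma=a(\tilde s-\ell(s)),\qquad\theta=a\vartheta,\qquad q_0=A+ar .
\]
We define $\eta$ by $\eta_y+i\eta_x=e^{\sigma-i\theta}$ and $\eta|_B=0$, and we define $\psi$ by \eqref{psiprob}. Then $D=0$ on $\Gamma\cap\{x\le0\}$. Problem \eqref{sys} is equivalent to the vanishing of
\begin{equation}\label{op}
\mathscr F(a,L,r,s)=\Big(\ell(s),\ \frac{D(L)}a-1,\ s-\frac{\log p-\log q}a(L\,\cdot)\Big)\in\R^2\times C([0,1]).
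\end{equation}
We consider $\mathscr F$ on the open set where $L>0$, $q_0>0$, and $p>0$ and $q_0^2+2D>0$ on $[0,L]$. At $a=0$ we set
\begin{equation}\label{op0}
\mathscr F(0,L,r,s)=\Big(\ell(s),\ \dot D(L)-1,\ s+\mu\dot D(L\,\cdot)+\frac rA\Big),\qquad\dot D(x):=\int_0^x\vartheta(x',1)\,dx' .
\end{equation}

\begin{lemma}\label{lem:op}
The map $\mathscr F$ is continuous for $a\ge0$. The difference between $s$ and its third component is bounded in $C^{1/2}([0,1])$ as long as $a,L,1/L,r,\|s\|_\infty$ are bounded and $p,q$ are bounded below. In particular, $\mathscr F(a,\cdot)$ is a locally compact perturbation of the identity.
\end{lemma}
\begin{proof}
On $\Gamma$ we have $D_x=e^\sigma\sin\theta$, so that $\|D\|_{W^{1,4}(0,L)}=O(a)$ by \eqref{CZ}. Comparing \eqref{psiprob} with the laminar solution gives $\|p-A\|_{C^{1/2}}=O(a)$. This proves the second claim. The function $\tilde s$ depends continuously on $(L,s)$, locally uniformly in $\cR$. With the above bounds, this gives continuity on $\{a>0\}$ and on $\{a=0\}$.

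Next, $|D_x-\theta|\le C(|\sigma\theta|+\theta^2)$, so that $D=a\dot D+O(a^2)$. H\"older's inequality and \eqref{CZ} show that
\begin{equation}\label{Ismall}
\|I\|_\infty\le C\sup_{x_0}\|D_x\|^2_{L^4(x_0,x_0+1)}=O(a^2),
\end{equation}
with a constant independent of $L$. Hence $p=A-\omega D+O(a^2)$ by \eqref{p}, and
\begin{equation}\label{expand}
\log p-\log q=\log(A/q_0)-\mu D+O(a^2).
\end{equation}
Thus \eqref{op} converges to \eqref{op0} as $a\to0$.
\end{proof}

\subsection{The linearized problem}
Consider the eigenvalue problem
\begin{equation}\label{eig}
\Delta\vartheta=0\ \text{ in }\cR,\qquad\vartheta_y=\lambda\vartheta\ \text{ on }\Gamma_L,\qquad\vartheta=0\ \text{ on }\partial\cR\setminus\Gamma_L,\qquad\vartheta\in H^1(\cR).
\end{equation}
Its lowest eigenvalue $\lambda_1(L)$ is the minimum of $\int_\cR|\nabla\vartheta|^2/\int_\Gamma\vartheta^2$. It is simple, and it is the only eigenvalue with a nonnegative eigenfunction, which is then positive on $\Gamma_L$. The eigenvalues are continuous in $L$, and $\lambda_1$ decreases strictly from $+\infty$ to $1$. By Lemma~\ref{lem:Q} there is a unique $L_0$ with $\lambda_1(L_0)=\mu$.

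\begin{lemma}\label{lem:index}
The map $\mathscr F(0,\cdot)$ has exactly one zero with $\vartheta\ge0$. This zero has $L=L_0$, is isolated, and has Leray--Schauder index $\pm1$.
\end{lemma}
\begin{proof}
Since $\tilde s_x=-\vartheta_y$, differentiating the third component of \eqref{op0} shows that the zeros correspond to solutions of \eqref{eig} with $\lambda=\mu$ and $\int_\Gamma\vartheta=1$. Such a solution determines $s$ through $\ell(s)=0$, and then determines $r$. This proves the first claim. Write $\vartheta_0,\dot D_0$ for the corresponding functions.

For $0\le t\le1$, replace $L$ in \eqref{op0} by $L_t=(1-t)L+tL_0$, and replace $\mu$ by $\mu_t=\mu+t(L-L_0)$. A zero with $L$ near $L_0$ must have $\lambda_1(L_t)=\mu_t$, and by monotonicity this forces $L=L_0$. So the zero is isolated, uniformly in $t$, and its index can be computed at $t=1$.

There the map is polynomial in $(L,r,s)$. An element $(L',r',s')$ of the kernel of its derivative satisfies
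\[
\ell(s')=0,\qquad\int_\Gamma\vartheta'=0,\qquad s'+(\mu\dot D'+L'\dot D_0)(L_0\,\cdot)+r'/A=0 .
\]
Hence $\vartheta'_y-\mu\vartheta'=L'\vartheta_0$ on $\Gamma_{L_0}$. Testing with $\vartheta_0$ gives $L'=0$. Then $\vartheta'$ is a multiple of $\vartheta_0$ with zero integral, so that $\vartheta'=0$. It follows that $s'=0$ and $r'=0$. The derivative is therefore invertible.
\end{proof}

\section{Uniform regularity}\label{sec:unif}
Throughout this section we consider monotone solutions of \eqref{sys} with $0<a<a_*$. For these, $D$ is nondecreasing on $\Gamma$, and $q^2\le A^2+2$ by \eqref{q0}.

\subsection{Bounds on the stream function}
\begin{proposition}\label{prop:p}
We have $c\le p\le C$ on $[0,L]$.
\end{proposition}
\begin{proof}
Let $0\le x_1<x_2\le L$ and $q_k=q(x_k)$. By \eqref{surf}, $q_2^3-q_1^3\le3(x_2-x_1)\max_{[x_1,x_2]}p$. Since $(q_2^2-q_1^2)/(q_2^3-q_1^3)\le1/q_2$, this gives
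\begin{equation}\label{diffq}
\frac{D(x_2)-D(x_1)}{x_2-x_1}\le\frac3{2q_2}\max_{[x_1,x_2]}p .
\end{equation}
We treat the two signs of $\omega$ separately.

\emph{Case $\omega\le0$.} By \eqref{p} and \eqref{I}, $p\le\Pi(D)$, which is the upper bound. The function $\Pi$ is nondecreasing, with $A\le\Pi(\tau)\le A+|\omega|\tau$. Inserting \eqref{diffq} into \eqref{I} and using $q\ge\sqrt{2D}$, we obtain $p\ge G(D)$, where
\[
G(\tau)=\Pi(\tau)-\frac{3|\omega|}{2\pi}\bigg(\Pi(\tau)\sqrt{\frac\tau2}+\int_\tau^{a_*}\frac{\Pi(\tau')}{\sqrt{2\tau'}}\,d\tau'\bigg).
\]
Recall that $q_*=\sqrt{2a_*}$ and $|\omega|q_*=|\gamma|<3-\sqrt3$. For $0<\tau\le a_*$ we therefore have
\[
G'(\tau)=\Pi'(\tau)\Big(1-\frac{3|\omega|}{2\pi}\sqrt{\frac\tau2}\Big)+\frac{3|\omega|}{4\pi}\frac{\Pi(\tau)}{\sqrt{2\tau}}\ge0 .
\]
Hence
\[
p\ge G(0)\ge A-\frac{3|\omega|}{2\pi}\Big(Aq_*+\frac{|\omega|q_*^3}6\Big)=q_*\bigg(\frac A{q_*}\Big(1-\frac{3|\gamma|}{2\pi}\Big)-\frac{\gamma^2}{4\pi}\bigg).
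\]
By \eqref{explicit}, $A/q_*$ is an increasing function of $\gamma$ on $[\sqrt3-3,0]$. So the last bracket is smallest at $\gamma=\sqrt3-3$, where it equals
\[
\frac{\sqrt3-1}2\Big(1-\frac{3(3-\sqrt3)}{2\pi}\Big)-\frac{(3-\sqrt3)^2}{4\pi}>0.144-0.128>0 .
\]

\emph{Case $\omega>0$.} Now \eqref{p} gives $p\ge m>0$. Suppose that along a sequence of solutions $M_j:=\max_{[0,L_j]}p_j=p_j(x_j)\to\infty$. We split the integral \eqref{I} for $I(x_j)$ at $|x'-x_j|=R/M_j$. In the near part we use \eqref{diffq} and $dD=q\,dq$, and in the far part we use $0\le D\le1$. This gives
\[
M_j\le A+\omega M_j\Big(\frac3{2\pi}\operatorname*{osc}_{|x-x_j|\le R/M_j}q_j+\frac1{\pi R}\Big).
\]
Fix $R$ large. Then the oscillation of $q_j$ on this interval is bounded below, and hence so is that of $D_j$.

By \eqref{surf}, the functions $\tilde D_j(x)=D_j(x_j+x/M_j)$ are equicontinuous. After extraction they converge locally uniformly to a nondecreasing function $\tilde D$. Its limits $D_\pm$ at $\pm\infty$ satisfy $0<\delta:=D_+-D_-\le1$. We may also assume that $q_{0,j}\to q_0\ge0$.

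Evaluate \eqref{quad} at $w=x_j+i-it/M_j$, where $t>0$, and divide by $M_j^2$. At $x'=x_j+x/M_j$, the kernel divided by $M_j$ converges to $-1/(\pi(x+it))$ and is bounded by $C/M_j+C/|x+it|$. Since the measures $d\tilde D_j$ have mass at most $1$, we can pass to the limit and obtain
\[
\omega^2\bigg(\int\frac{\tilde D\,d\tilde D}{x+it}\bigg)^2=\int\frac{d\tilde D}{x+it}\int\frac{\omega^2\tilde D^2-q_0^2-2\tilde D}{x+it}\,d\tilde D .
\]
Multiplying by $(it)^2$ and letting $t\to\infty$ yields
\[
\delta\int_{D_-}^{D_+}(q_0^2+2\tau)\,d\tau=\omega^2\bigg(\delta\int_{D_-}^{D_+}\tau^2\,d\tau-\Big(\int_{D_-}^{D_+}\tau\,d\tau\Big)^2\bigg)=\frac{\omega^2\delta^4}{12}.
\]
The left hand side is at least $\delta^3$. Hence $\omega^2\ge12/\delta\ge12$, a contradiction.
\end{proof}

\subsection{Bounds on the length of the surface}
\begin{proposition}\label{prop:L}
Let $a_1<a_*$. There is a constant $C$, depending also on $a_1$, such that for $0<a\le a_1$
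\[
\|\sigma\|_\infty+|q_0-A|\le Ca,\qquad 1/C\le L\le C .
\]
\end{proposition}
\begin{proof}
By \eqref{q0}, $q\ge Q(a_1)^{1/2}>0$ and $q=A+O(a)$. Proposition~\ref{prop:p} and \eqref{surf} then give $D_x\le C$, so that $I=O(a)$ by \eqref{I} and $p=A+O(a)$ by \eqref{p}. Hence $\sigma=O(a)$ on $\Gamma_L$, and so in $\cR$. Now \eqref{CZ} gives $a=D(L)\le C\int_0^L|\theta|\,dx\le CLa$, which bounds $L$ from below.

Suppose that $L_j\to\infty$ along a sequence with $a_j\to a\in[0,a_1]$.

\emph{Case $a>0$.} Since $D_j$ is monotone and bounded, there are intervals in $(0,L_j)$ whose lengths tend to infinity and on which the oscillation of $D_j$ tends to zero. Let $x_j$ be their midpoints, and assume that $D_j(x_j)\to\tau\in[0,a]$. Then $I_j(x_j+\cdot)\to0$ locally uniformly. By \eqref{sigprob} and \eqref{p},
\[
|z_j'(x_j+\tfrac i2)|\to\Pi(\tau)\,(q_0^2+2\tau)^{-1/2},\qquad\text{where }q_0^2=Q(a).
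\]
By \eqref{cauchy} the same limit is $1-\tau$. As $\Pi(\tau)=(1-\tau)\hat q(1-\tau)$, we conclude that $\beta(\tau)=Q(a)$.

If $\tau=0$, this says that $Q(0)=Q(a)$. If $\tau>0$, we evaluate \eqref{quad} at $x_j+i/2$ and argue as for \eqref{q0} to obtain $Q(\tau)=Q(a)$. Then $\beta(\tau)=Q(\tau)$, that is, $Q'(\tau)=0$. Both possibilities contradict Lemma~\ref{lem:Q}.

\emph{Case $a=0$.} We drop the index $j$. Let $\Lambda$ be the Dirichlet-to-Neumann operator on $\Gamma$ for harmonic functions vanishing on $B$. Take a positive eigenfunction of \eqref{eig} on an interval so long that $\lambda_1<\mu$. Off this interval its normal derivative is negative. The normal derivative has no mass at the end points, because the harmonic conjugate is continuous. Mollifying and translating, we obtain $L_1>0$ and $0\le\varphi_1\in C_c^\infty(0,L_1)$ with $\mu\varphi_1-\Lambda\varphi_1>0$ on all of $\R$. For $L\ge L_1+1$, let
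\[
\varphi(x)=\int_0^{L-L_1}\varphi_1(x-t)\,dt .
\]
Then $\varphi\in C_c^\infty(0,L)$ and $\mu\varphi-\Lambda\varphi\ge c$ on $[0,L]$. Moreover $\varphi_x$ is bounded and is supported in two intervals of length $L_1$.

The estimates \eqref{Ismall} and \eqref{expand} are uniform in $L$. They show that
\[
\xi_x=e^\sigma\cos\theta=\text{constant}-\mu D+O(a^2+\theta^2)\qquad\text{on }\Gamma_L .
\]
We multiply by $\varphi_x$ and integrate. Since $\xi_{xx}=-\Lambda D_x$, we have $\int\xi_x\varphi_x=\int D_x\Lambda\varphi$. Using \eqref{CZ}, we find
\[
ca\le\int_0^L(\mu\varphi-\Lambda\varphi)\,D_x\,dx\le Ca^2 .
\]
This is impossible for small $a$.
\end{proof}

\subsection{Estimates near the front}
The next bounds remain valid as $q_0\to0$. We write $\varrho=\min\{|w-i|,1\}$.

\begin{proposition}\label{prop:front}
If $a_*/2\le a<a_*$, then $L\ge c$,
\begin{equation}\label{Dq}
D(x)\le Cx^{2/3},\qquad q(x)\ge c\min\{x,1\}^{1/3}\qquad\text{for }0\le x\le L,
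\end{equation}
and
\begin{equation}\label{zprime}
c\,(q_0^3+\varrho)^{-1/3}\le|z'|\le C\varrho^{-1/3}\qquad\text{in }\cR .
\end{equation}
\end{proposition}
\begin{proof}
Proposition~\ref{prop:p} and \eqref{surf} give $q^3\le q_0^3+Cx$. This implies the bound on $D$, and hence $L\ge c$. Since $q\le C$, we also have $\sigma\ge-C$ in $\cR$.

The map $t=(1+e^{\pi w})^{1/2}$ takes $\cR$ onto the first quadrant. It sends the bed and the first lid to the real axis, and it sends the point $x>0$ of $\Gamma$ to $i(e^{\pi x}-1)^{1/2}$. By even reflection, $\sigma$ becomes a bounded harmonic function on $\re t>0$. On the imaginary axis we have
\[
\sigma\ge-C-\tfrac23\log|t+q_0^{3/2}| .
\]
Indeed, for $x\le L$ this follows from $q^3\le q_0^3+Cx$, and for $x\ge L$ it follows from $\sigma\ge-C$ and $L\ge c$. By the Poisson formula the inequality holds throughout the half-plane. Since $|t|^2$ is comparable to $|w-i|$ near $w=i$, the lower bound in \eqref{zprime} follows.

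Next we evaluate \eqref{cauchy} on the first lid, at $w=i-r$ with $q_0^3\le r\le1$. For any $M\ge1$,
\[
cr^{-1/3}\le z'(i-r)=1+\int_0^L\frac{dD(x')}{e^{\pi(r+x')}-1}\le1+\frac{D(Mr)}{\pi r}+C(Mr)^{-1/3}.
\]
In the last step we integrated by parts on $x'>Mr$ and used the bound on $D$. Fixing $M$ large and then $r_0$ small, we find that $D(Mr)\ge cr^{2/3}$ for $q_0^3\le r\le r_0$. For $x\le Mq_0^3$ we have $q\ge q_0\ge(x/M)^{1/3}$. Since $q$ is increasing, this proves \eqref{Dq}.

Finally, \eqref{cauchy} shows that $0<z'\le1-a$ on the second lid. Together with \eqref{Dq}, this gives $\sigma\le C-\frac23\log|t/(1+t)|$ on the imaginary axis, and hence in the half-plane. This is the upper bound in \eqref{zprime}.
\end{proof}

\section{Existence results}\label{sec:exist}
\subsection{Global continuation}
\begin{theorem}\label{thm:aux}
Problem \eqref{sys} has a monotone solution for every $a\in(0,a_*)$.
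\end{theorem}
\begin{proof}
Fix $a_1\in(0,a_*)$. Let $Z$ consist of the zeros of $\mathscr F$ with $0<a\le a_1$ which are monotone, together with the zero at $a=0$ from Lemma~\ref{lem:index}.

By Propositions~\ref{prop:p} and~\ref{prop:L}, the quantities $L,1/L,r,\|s\|_\infty$ are bounded on $Z$, and $p,q$ are bounded below. By Lemma~\ref{lem:op}, $s$ is bounded in $C^{1/2}$. Thus every sequence in $Z$ has a subsequence converging to a zero of $\mathscr F$.

Along any convergent sequence of zeros, $s$ is bounded in $C^{1/2}$. As in Lemma~\ref{lem:reg}, $\sigma$ and $\vartheta$ are then bounded in $C^{1/4}$, and so they converge locally uniformly on $\Gamma$. In particular, a limit of points of $Z$ has $\vartheta\ge0$ and $a\vartheta\le\pi$. It belongs to $Z$, by Proposition~\ref{prop:closed} if $a>0$ and by Lemma~\ref{lem:index} if $a=0$. Hence $Z$ is compact.

Proposition~\ref{prop:open}, and the fact that the zero in Lemma~\ref{lem:index} is isolated, show that $Z$ is relatively open in the set of all zeros with $0\le a\le a_1$. By Lemma~\ref{lem:index} and Theorem~\ref{thm:LS}, $Z$ contains a point with $a=a_1$.
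\end{proof}

\subsection{Passage to the limit}
\begin{proposition}\label{prop:limit}
There is a solution of \eqref{euler}, except possibly for the $C^1$ regularity of $\cS$ at the front, which satisfies Theorem~\ref{thm:main}\textup{(i)}. Its conformal map satisfies \eqref{Dq} and \eqref{zprime} with $q_0=0$ and $L=\infty$. Moreover $\psi\in C^{1+1/4}(\overline\cR)$ and $c\le p\le C$ for $x\ge0$.
\end{proposition}
\begin{proof}
Take monotone solutions with $a_j\nearrow a_*$, normalized by $z_j(i)=i$. By \eqref{q0}, $q_{0,j}\to0$. By \eqref{zprime}, the maps $z_j$ are equicontinuous, and $|z_j'|^2$ is bounded in $L^r$ on unit squares for every $r<3$. Hence $\psi_j$ is bounded in $C^{1+\alpha}(\overline\cR)$ for every $\alpha<1/3$.

After extraction, $L_j\to L\in(0,\infty]$, $z_j\to z$ locally uniformly on $\overline\cR$, and $\psi_j\to\psi$ locally in $C^1$. By Lemma~\ref{lem:reg}, $z_j'$ converges locally uniformly on $\overline\cR\setminus\{i\}$, and smoothly up to $\Gamma_L$. The limit satisfies \eqref{psiprob} and \eqref{sigprob} with $q_0=0$, as well as \eqref{Dq} and \eqref{zprime}. Since the kernel of $\cK$ decays exponentially as $x'\to+\infty$, it also satisfies \eqref{cauchy}.

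By \eqref{Dq}, $D$ is not constant on $\Gamma$. The proof of Proposition~\ref{prop:closed} then shows that $v>0$ in $\cR$ and $0<\theta<\pi$ on $\Gamma_L$.

We claim that $L=\infty$. Otherwise the limit has a second lid, on which $D=a_*$ and $v=0$. By \eqref{CR} and the Hopf lemma, $U_x=v_y<0$ there. But $U=\sqrt{2a_*}=q_*$ at $x=L$, while \eqref{cauchy} gives $U\to\hat q(h)=q_*$ as $x\to+\infty$. This contradiction proves the claim.

Let $a_\infty\in(0,a_*]$ be the limit of $D(x)$ as $x\to+\infty$. The argument for \eqref{q0} gives $Q(a_\infty)=0$, so that $a_\infty=a_*$ by Lemma~\ref{lem:Q}. By \eqref{cauchy}, $(z',F)$ tends to $(1,A)$ as $x\to-\infty$ and to $(h,q_*+\omega a_*)$ as $x\to+\infty$. The convergence is uniform in $y$ because of the H\"older bounds in Lemma~\ref{lem:reg}.

By the maximum principle $0<\theta<\pi$ in $\cR$. Thus $\re(iz')>0$, and $z$ is injective because $\cR$ is convex. The curve $z(\Gamma)$ is simple and lies above the bed. It consists of the lid, followed by a curve $\cS$ whose height decreases strictly from $1$ to $h$. Since $z$ is proper, it maps $\cR$ onto the domain $\Omega$ between this curve and the bed.

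The function $\Psi=\psi\circ z^{-1}$ solves \eqref{stream}, and the limits of $z'$ and $F$ give \eqref{asym}. Finally $|\nabla\Psi|=|\nabla\psi|/|z'|\le C\varrho^{1/3}$. So the velocity is continuous on $\overline\Omega$ and vanishes at the front.
\end{proof}

\subsection{Proof of the main result}
It remains to study the slope of the surface. For the angle at the front we use an integrated form of the monotonicity formula of Varvaruca and Weiss \cite{vw,vw:vort}; see also \cite{cww:extreme}. The two-sided bounds in Proposition~\ref{prop:front} spare us the analysis of degenerate blow-up limits.

\begin{proposition}\label{prop:angle}
The solution in Proposition~\ref{prop:limit} satisfies $\theta(x,1)\to\pi/3$ as $x\searrow0$.
\end{proposition}
\begin{proof}
Let $\mathbf x=(X,Y-1)$ and $r=|\mathbf x|=|z-i|$. We first check that
\begin{equation}\label{rrho}
c\varrho^{2/3}\le r\le C\varrho^{2/3}\qquad\text{for small }\varrho .
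\end{equation}
Integrating \eqref{zprime} gives the upper bound. On the lid $z'$ is real and positive, so that \eqref{zprime} also gives the lower bound there. The bound on $|z'|$ extends it to a thin sector adjacent to the lid. Outside this sector we use $r\ge D$. The function $D$ is positive and harmonic, and its boundary values are at least $cx^{2/3}$ for small $x>0$. Hence $D\ge c\varrho^{2/3}$ there.

Let $\chi=m-\Psi$, so that $\Delta\chi=-\omega$. Near the front, $|\chi|\le Cr^{3/2}$ and $|\nabla\chi|\le Cr^{1/2}$. The tensor
\[
T=\nabla\chi\otimes\nabla\chi-\big(\tfrac12|\nabla\chi|^2-\omega\chi+D\big)\,\mathrm{Id}
\]
has divergence $-\nabla D$, and it annihilates the normal on $\cS$. Since $\mathbf x\cdot\nabla D=D$, a direct calculation shows that
\[
J:=\frac1{r^3}\Big(T\mathbf x-\tfrac32\chi\nabla\chi+\frac{9\chi^2}{4r^2}\mathbf x\Big)
\qquad\text{satisfies}\qquad
\operatorname{div}J=-\frac3{r^5}\big(\mathbf x\cdot\nabla\chi-\tfrac32\chi\big)^2+\frac{\omega\chi}{2r^3}.
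\]
The field $J$ has no flux through $\cS$. It has none through the lid either, because $\chi=0$ and $\mathbf x$ is tangent there. We have $|J|\le C/r$, and the image of a small semicircle $|w-i|=\varrho$ has length at most $C\varrho^{2/3}$. So by \eqref{rrho} the flux through this image is bounded. As $\chi/r^3$ is integrable, we conclude that
\begin{equation}\label{weiss}
\int_{\Omega\cap\{r<r_0\}}\frac{(\mathbf x\cdot\nabla\chi-\frac32\chi)^2}{r^5}\,dX\,dY<\infty\qquad\text{for small }r_0>0 .
\end{equation}

For $\im w\le0$ and small $\lambda>0$, let $z_\lambda(w)=\lambda^{-2/3}(z(i+\lambda w)-i)$. By \eqref{zprime}, $|z_\lambda'|$ is comparable to $|w|^{-1/3}$. On the positive real axis, $\log|z'_\lambda|$ is locally bounded in $C^{1/4}$. This follows from \eqref{sigprob}, since $p$ is H\"older continuous and $q^3$ is Lipschitz and comparable to $x$. Hence every sequence $\lambda\to0$ has a subsequence along which $z_\lambda\to z_0$ in $C^1$, locally on $\{\im w\le0,\ w\ne0\}$. At the same time
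\[
\lambda^{-1}\big(m-\psi(i+\lambda w)\big)\to-p(0)\im w\qquad\text{locally in }C^1 .
\]

The integral in \eqref{weiss} is invariant under this scaling, and so its contribution from any fixed half-annulus in $w$ tends to zero. The vector field $\mathbf x$ corresponds to $z_\lambda/z_\lambda'$. Since $p(0)>0$, we obtain
\[
\im\Big(\frac{z_0}{z_0'}-\frac32w\Big)=0 .
\]
The holomorphic function in brackets is therefore constant. It is $O(|w|)$, and so it vanishes. Because $z_0'>0$ on the negative real axis, it follows that $z_0'$ is a positive multiple of $(-w)^{-1/3}$. Its argument on the positive real axis is $-\pi/3$. As the sequence was arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:angle}, the surface in Proposition~\ref{prop:limit} is $C^1$ up to the front and satisfies (ii). So we have a gravity current with properties (i) and (ii).

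Now let $\omega\le0$, and consider $f=2D-v^2$. This function is bounded and superharmonic in $\cR$. It equals $2$ on the bed, $0$ on the lid, and $U^2$ on the free surface. Hence $f>0$ in $\cR$.

Suppose that $\theta(x,1)$ reaches $\pi/2$. By Proposition~\ref{prop:angle} there is a first point $x>0$ where it does so, and there $\theta_x\ge0$. At this point $U=0$, $f=0$ and $D_y=-\xi_x=0$. Also $v=q$ and $U_x=-q\theta_x$. By \eqref{CR},
\[
f_y=-2vv_y=2q\,(q\theta_x-\omega D_x)\ge0,
\]
which contradicts the Hopf lemma. Thus $0<\theta<\pi/2$ on the whole surface, and (iii) follows. Returning to dimensional variables completes the proof.
\end{proof}

\appendix
\section{Abstract continuation theorem}\label{app}
We use the homotopy invariance of the Leray--Schauder degree \cite{ls,deimling} in the following form.

\begin{theorem}\label{thm:LS}
Let $\mathscr X$ be a Banach space, and let $\mathscr O$ be a relatively open subset of $[0,a_1]\times\mathscr X$. Let $\mathscr F\colon\mathscr O\to\mathscr X$ be continuous, with $(a,u)\mapsto u-\mathscr F(a,u)$ locally compact. Suppose that $Z$ is a compact and relatively open subset of $\mathscr F^{-1}(0)$, and that $Z\cap\{a=0\}$ is a single point with nonzero index. Then $Z\cap\{a=a_1\}$ is not empty.
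\end{theorem}
\begin{proof}
Choose a relatively open neighborhood $\mathscr N$ of $Z$ so small that its closure lies in $\mathscr O$, contains no other zeros, and has a precompact image under $u-\mathscr F$. The degree of $\mathscr F(a,\cdot)$ on the slice of $\mathscr N$ at $a$ does not depend on $a$, and it is nonzero for $a=0$.
\end{proof}

\end{document}
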